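\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cfin}{c^{\mathrm{fin}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Porous Heisenberg sets and $L^1$]{A subset of the Heisenberg group embeds into $L^1$ if and only if it is porous}
\author{Claude}
\date{Autonomous unpublished manuscript}

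\begin{abstract}
Cheeger and Kleiner proved that the Heisenberg group $\bH$ has no bi-Lipschitz embedding into $L^1$. We determine the subsets of $\bH$ that do have one: they are exactly the porous sets. Moreover, the finite subsets of a porous set embed into every non-superreflexive Banach space, with distortion depending only on the porosity constant. More generally, a subset of any Carnot group embeds into $L^1$ if none of its weak tangents contains a subgroup generated by two independent horizontal vectors. This condition is also necessary when no two such vectors commute. Finally, we give an explicit compact porous subset of $\bH$ that embeds into no Banach space with the Radon--Nikod\'ym property. As a consequence we obtain a Markov $4$-convex test space for superreflexivity, which answers a question of Ostrovskii.
\end{abstract}

\subjclass[2020]{Primary 30L05; Secondary 46B85, 53C17}
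\keywords{Heisenberg group, Carnot group, bi-Lipschitz embedding, porous set, superreflexivity}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space and $V$ a real Banach space. The \emph{distortion} $c_V(X)\in[1,\infty]$ is the infimum of the numbers $D\geq1$ for which some $f:X\to V$ satisfies
\[ d(p,q)\leq \|f(p)-f(q)\|\leq D\,d(p,q)\qquad\text{for all }p,q\in X.\]
We say that $X$ \emph{embeds} into $V$ if $c_V(X)<\infty$. We write $\cfin_V(X)$ for the supremum of $c_V(X')$ over the finite sets $X'\subset X$, and $L^1$ for $L^1([0,1])$.

The Heisenberg group $\bH$ is the basic example of a doubling space with poor embedding properties. By the work of Pansu \cite{Pansu} and Semmes \cite{Semmes}, it embeds into no Euclidean space. The same holds for every target with the Radon--Nikod\'ym property \cite{CK06,LN}. The space $L^1$ lacks this property, and it is of particular interest because of its role in the Sparsest Cut problem \cite{LN}. Cheeger and Kleiner \cite{CK10} proved that $\bH$ does not embed into $L^1$ either. Their theorem was made quantitative in \cite{CKN}, given its sharp form by Naor and Young \cite{NY}, and extended to all nonabelian Carnot groups by Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi Golo \cite{EGLNN}.

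How much of $\bH$ is needed for these theorems? A set $E$ is \emph{$c$-porous} if each ball of radius $r$ centered on $E$ contains a ball of radius $r/c$ that misses $E$, and it is \emph{porous} if this holds for some $c$. A non-porous set has rescaled copies converging to all of $\bH$, so it does not embed into Euclidean space or into $L^1$. Chousionis, Li, Vellis and Zimmerman \cite{CLVZ} studied the embeddability of subsets of $\bH$ and asked whether failure of porosity is the only obstruction. They embedded lines, planes and several classes of smooth surfaces into Euclidean spaces, but they also found a compact porous set that does not embed into Hilbert space. Our main theorem says that for $L^1$ it is the only obstruction.

\begin{thm}\label{thm:main}
The following are equivalent for a set $E\subset\bH$.
\begin{enumerate}
\item $E$ is porous.
\item $E$ embeds into $L^1$.
\item $\cfin_V(E)<\infty$ for every non-superreflexive Banach space $V$.
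\end{enumerate}
If $E$ is $c$-porous, the distortions in (2) and (3) are bounded in terms of $c$ alone.
\end{thm}

No regularity of $E$ is assumed. A counting argument shows that sets of Assouad dimension less than $4$ are porous, so the theorem applies to every Ahlfors regular subset of $\bH$ of dimension less than $4$. The closest earlier embedding theorem is due to Cheeger and Kleiner \cite{CK13}, who showed that spaces with a Lipschitz light map to $\R$ embed into $L^1$. Compact spaces of that kind have topological dimension at most one, whereas a porous subset of $\bH$ can contain surfaces.

Theorem \ref{thm:main} comes from a result valid in every Carnot group. A \emph{rank two subgroup} is a connected subgroup whose Lie algebra is generated by two linearly independent horizontal vectors. We call a set \emph{slim} if none of its weak tangents contains a rank two subgroup; see \S\ref{sec:carnot} for weak tangents.

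\begin{thm}\label{thm:carnot}
Let $E$ be a slim subset of a Carnot group. There is $D<\infty$ such that $c_{L^1}(E)\leq D$ and $\cfin_V(E)\leq D$ for every non-superreflexive Banach space $V$.
\end{thm}

\begin{cor}\label{cor:carnot}
Let $G$ be a nonabelian Carnot group.
\begin{enumerate}
\item Suppose that no two linearly independent horizontal vectors commute, as is the case in a free Carnot group. Then a subset of $G$ embeds into $L^1$ if and only if it is slim.
\item The subsets of $G$ that embed into $L^1$ are exactly the porous ones if and only if $G$ has rank two.
\end{enumerate}
\end{cor}

The class of targets in Theorem \ref{thm:main} cannot be enlarged. Let $\mathcal C\subset[0,1]$ be the middle-thirds Cantor set, and let $\mathcal C_{\N}$ be the set of nonnegative integers with no ternary digit equal to $1$. The next result strengthens \cite[Theorem 1.4]{CLVZ}.

\begin{thm}\label{thm:rnp}
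The compact porous set $X=[0,1]\times\mathcal C\times[0,1]\subset\bH$ embeds into no Banach space with the Radon--Nikod\'ym property. In particular, it embeds neither into $\ell^1$ nor into $L^p$ for $1<p<\infty$.
\end{thm}

\begin{cor}\label{cor:test}
The following are equivalent for a Banach space $V$.
\begin{enumerate}
\item $V$ is not superreflexive.
\item $\cfin_V(E)<\infty$ for every porous $E\subset\bH$.
\item The set $Y=\Z\times\mathcal C_{\N}\times\Z\subset\bH$ embeds into $V$.
\end{enumerate}
\end{cor}

Ostrovskii \cite[Problem 2.30]{Ost16} asked whether superreflexivity has a test space that is Markov $p$-convex for some finite $p$. He observed that the integer Heisenberg group would qualify, except that it does not embed into every non-superreflexive space. Since $\bH$ is Markov $4$-convex \cite{Li}, the set $Y$ gives a positive answer.

We do not characterize the subsets of $\bH$ that embed into Euclidean spaces. Nor do we obtain a necessary and sufficient condition for $L^1$ in the higher Heisenberg groups, which contain Euclidean planes. Our distortion bounds rely on compactness and are not explicit.

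The proof of Theorem \ref{thm:carnot} has two parts. In the first we assign one of finitely many horizontal coordinates $u$ to each location and scale of $E$. This is done so that the balls assigned to $u$ satisfy a Carleson packing condition along curves on which $u$ is almost constant. The result is a quantitative relative of the decomposition of planar null sets by Alberti, Cs\"ornyei and Preiss \cite{ACP}, and of the coarse tangent fields that David, Eriksson-Bique and Schul \cite{DES} construct in Hilbert space.

In the second part we start from $u$, viewed as a map into a geodesic of $L^1$, and thicken this geodesic in each ball assigned to $u$. The packing condition lets us keep the image of every smaller ball inside a geodesic, so the operation can be repeated without increasing the Lipschitz constant. Monotone geodesics of $L^1$ also underlie the construction in \cite{CK13}. The passage to non-superreflexive targets through the summing norm goes back to Bourgain \cite{Bourgain} and to Johnson and Schechtman \cite{JS}.

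Section \ref{sec:prelim} collects background and two lemmas on curves. The two parts of the proof occupy Sections \ref{sec:decomp} and \ref{sec:embed}, and the latter ends with the proofs of Theorems \ref{thm:main} and \ref{thm:carnot} and Corollary \ref{cor:carnot}. Theorem \ref{thm:rnp} and Corollary \ref{cor:test} are proved in Section \ref{sec:rnp}.

\section{Preliminaries}\label{sec:prelim}

The notation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on the ambient group and on any subscripts shown, and $A\simeq B$ means $A\lesssim B\lesssim A$. The Lebesgue measure of $S\subset\R$ is $|S|$. Open and closed balls are written $B(x,r)$ and $\overline B(x,r)$.

\subsection{Carnot groups}\label{sec:carnot}
A \emph{Carnot group} is a connected, simply connected nilpotent Lie group $G$ whose Lie algebra $\fg=\fg_1\oplus\dots\oplus\fg_\iota$ is graded and generated by the space $\fg_1$ of \emph{horizontal} vectors. Its \emph{rank} is $\nu=\dim\fg_1$. We assume $\nu\geq2$, since otherwise $G=\R$. We denote the identity by $0$ and the dilations by $\delta_s$.

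An inner product on $\fg_1$ determines the Carnot--Carath\'eodory metric $d$. This metric is proper, geodesic, doubling, left invariant and homogeneous under dilations. The projection $\pi:G\to\fg_1$ is a $1$-Lipschitz homomorphism. A Lipschitz curve in $G$ is determined by its projection and one of its points. For $v\in\fg_1$, the \emph{line} $t\mapsto p\exp(tv)$ is a geodesic of speed $|v|$. A \emph{coordinate} is a function $u=\lambda\circ\pi$, where $\lambda$ is a linear functional of norm one on $\fg_1$.

The Heisenberg group $\bH$ is $\R^3$ with the product
\[(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(xy'-x'y)\big).\]
It has rank two, $\pi(x,y,z)=(x,y)$, and $d$ is comparable to the Kor\'anyi metric.

A \emph{similarity} of $G$ is a left translation followed by a dilation. Sets $A_j$ \emph{converge} to a nonempty closed set $A$ if $\dist(\cdot,A_j)\to\dist(\cdot,A)$ locally uniformly. Any sequence of sets containing $0$ has a convergent subsequence. A \emph{weak tangent} of a family $\mathscr E$ of subsets of $G$ is a limit of sets $\phi_j(E_j)$, where $E_j\in\mathscr E$ and the $\phi_j$ are similarities. A weak tangent of a weak tangent of $\mathscr E$ is again a weak tangent of $\mathscr E$. The family is \emph{slim} if none of its weak tangents contains a rank two subgroup. A single set is regarded as a family with one member.

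\begin{lem}\label{lem:porous}
If $E\subset G$ is not porous, then $G$ is a weak tangent of $E$. If $G$ has rank two, then for each $c$ the family of all $c$-porous subsets of $G$ is slim.
\end{lem}

\begin{proof}
If $E$ is not porous, there are balls $B(x_j,r_j)$ lying within distance $r_j/j^2$ of $E$. Then $\delta_{j/r_j}(x_j^{-1}E)\to G$. Similarities preserve $c$-porosity, and $c$-porous sets cannot converge to $G$. When $\nu=2$, the only rank two subgroup is $G$.
\end{proof}

\subsection{Banach spaces}
We use three standard facts. First, if $T$ is a weak tangent of $E$, then $\cfin_V(T)\leq\cfin_V(E)$, by approximation of finite subsets. Second, if $\cfin_V(X)<\infty$, then $X$ embeds into an ultrapower of $V$. Third, $c_{L^1}(X)=\cfin_{L^1}(X)$ for separable $X$. For the last two see \cite{OstBook}.

The \emph{summing norm} of $\varphi\in L^1$ is
\[\|\varphi\|_*=\max\Big\{\Big|\int_I\varphi\Big| : I\subset[0,1]\text{ is an interval}\Big\}\leq\|\varphi\|_1.\]
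Given $1$-Lipschitz maps $f_1,\dots,f_m:G\to L^1$, we can transplant them to $m$ disjoint subintervals and average them. This gives a $1$-Lipschitz map $f:G\to L^1$ with
\begin{equation}\label{eq:concat}
\|f(p)-f(q)\|_*\geq\frac1m\max_j\|f_j(p)-f_j(q)\|_*.
\end{equation}

\begin{lem}\label{lem:james}
Let $E$ be a finite metric space, and let $f:E\to L^1$ be $1$-Lipschitz with $\|f(p)-f(q)\|_*\geq d(p,q)/D$ for all $p,q$. Then $c_V(E)\leq4D$ for every non-superreflexive $V$.
\end{lem}

\begin{proof}
Cut $[0,1]$ into consecutive intervals $I_1,\dots,I_m$ so that each of the maxima $\|f(p)-f(q)\|_*$ is attained on a union of consecutive $I_j$. By a theorem of James \cite{James}, there are $x_1,\dots,x_m\in V$ and $x_1^*,\dots,x_m^*\in V^*$ of norm at most one with $x_i^*(x_j)=\frac12$ for $i\leq j$ and $x_i^*(x_j)=0$ for $i>j$. Hence
\[\frac14\max_{i\leq i'}\Big|\sum_{j=i}^{i'}a_j\Big|\leq\Big\|\sum_ja_jx_j\Big\|\leq\sum_j|a_j|,\]
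and $p\mapsto\sum_j\big(\int_{I_j}f(p)\big)x_j$ has distortion at most $4D$.
\end{proof}

\subsection{Lipschitz curves}
Let $\g:[0,\ell]\to G$ be $1$-Lipschitz. A time $t$ is \emph{$(\theta,R)$-flat} if the window $W(t,R)=[t-200R,t+200R]$ lies in $[0,\ell]$ and $\pi\circ\g$ is within $\theta R$ of an affine map on it. The first lemma is a well known form of quantitative differentiation, cf.\ \cite{Dor}.

\begin{lem}\label{lem:flat}
For $\theta\in(0,1)$ and $A\geq1$,
\[\sum_{R\in2^{\Z},\ R\leq A\ell}\big|\{t\in[0,\ell]:t\text{ is not $(\theta,R)$-flat}\}\big|\lesssim_{\theta,A}\ell.\]
\end{lem}

\begin{proof}
The times whose window leaves $[0,\ell]$ contribute at most $800A\ell$. Extend $g=\pi\circ\g$ to $\R$ by constants, and put $D_bg(s)=g(s+b)-2g(s)+g(s-b)$. Fix $m$ with $2^{-m}\leq\theta/4$, let $b=2^{-m}R$, and cut $W(t,R)$ into $n=400\cdot2^m$ intervals of length $b$. If $|D_bg|\leq\theta b/(2n^2)$ at all the division points, then $g$ is within $\theta R$ of an affine map on $W(t,R)$. By Chebyshev's inequality, the remaining non-flat times therefore have measure $\lesssim_\theta b^{-2}\|D_bg\|_2^2$. Plancherel's theorem gives $\sum_{b\in2^\Z}b^{-2}\|D_bg\|_2^2\lesssim\|g'\|_2^2\leq\ell$.
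\end{proof}

\begin{lem}\label{lem:line}
For each coordinate $u=\lambda\circ\pi$ and each $\e>0$, the following holds for all sufficiently small $\theta>0$. Suppose that $t$ is $(\theta,R)$-flat for a $1$-Lipschitz curve $\g$, and that
\[ |u\circ\g-u(\g(t))|\leq\theta R\ \text{ on }W(t,R),\qquad d(\g(t-200R),\g(t))\geq(1-\theta)R.\]
If $d(p,\g(t))\leq\theta R$, then there is a unit vector $v\in\ker\lambda$ such that every point $p\exp(sv)$ with $|s|\leq R$ lies within $\e R/4$ of $\g(W(t,R))$.
\end{lem}

\begin{proof}
Normalize so that $R=1$, $t=0$ and $\g(0)=0$, and consider a sequence of counterexamples with $\theta\to0$. A subsequence of the curves converges uniformly on $[-200,200]$ to a Lipschitz curve with affine projection. The limit is thus $s\mapsto\exp(sw)$, where $w\in\ker\lambda$ and $200|w|\geq1$. Far along the subsequence, $v=w/|w|$ has the required property, a contradiction.
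\end{proof}

\section{Decomposition of slim sets}\label{sec:decomp}

The goal of this section is Proposition \ref{prop:decomp}. In \S\ref{sec:towers} we draw a consequence of slimness at a single scale. In \S\ref{sec:labels} we use it to label the locations and scales of a set, and in \S\ref{sec:packing} we prove the packing estimate.

\begin{defn}\label{def:carleson}
Let $u$ be a coordinate and let $\g:[0,\ell]\to G$ be $1$-Lipschitz. A time $t\in[0,\ell]$ is \emph{$(u,\eta,r)$-level} if
\begin{align}
d(\g(s),\g(t))&\geq(t-s)/200&&\text{for all }s\in[0,t],\label{eq:level1}\\
|u(\g(s))-u(\g(t))|&\leq\eta(|s-t|+r)&&\text{for all }s\in[0,\ell].\label{eq:level2}
\end{align}
A finite sequence $(F_k)_{k=0}^{k_1}$ of finite subsets of $G$ is \emph{$(u,\eta,C)$-Carleson} if every such curve satisfies
\[\sum_{k:\ 2^{-k}\leq\ell}\big|\{t: t\text{ is $(u,\eta,2^{-k})$-level and }\dist(\g(t),F_k)<3\cdot2^{-k}\}\big|\leq C\ell.\]
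\end{defn}

Put $N=\nu\dim\fg$. Fix functionals $\lambda_1,\dots,\lambda_N$ of norm one on $\fg_1$, any $\nu$ of which are linearly independent, and let $u_i=\lambda_i\circ\pi$.

\begin{prop}\label{prop:decomp}
For every slim family $\mathscr E$ there are $\eta,C>0$ with the following property. If $E$ is a finite subset of a member of $\mathscr E$ and $k_1\in\N$, then we can write
\[E=F_k^1\cup\dots\cup F_k^N\qquad(0\leq k\leq k_1)\]
so that, for each $i$, the sequence $(F^i_k)_k$ is $(u_i,\eta,C)$-Carleson.
\end{prop}

Adding subsets of its members to $\mathscr E$ preserves slimness, so we assume that $\mathscr E$ contains them all.

\subsection{Towers of lines}\label{sec:towers}
Let $\sigma$ be a permutation of $\{1,\dots,N\}$. A \emph{tower of height $a\leq N$} for $\sigma$ is a chain of nonempty closed sets $T_0\supset\dots\supset T_a$ with the following property: for $1\leq b\leq a$ and $p\in T_b$, there is a unit vector $v\in\ker\lambda_{\sigma(b)}$ with $p\exp(\R v)\subset T_{b-1}$. Similarities and limits take towers to towers.

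The next proof gains one invariant direction at a time by passing to limits, in the spirit of \cite{AKL}.

\begin{lem}\label{lem:tower}
If $T_0\supset\dots\supset T_N$ is a tower, then $T_0$ is not slim.
\end{lem}

\begin{proof}
Suppose that a tower of height $a\geq1$ has $T_a\supset H=\exp\fh$, where $\fh$ is a dilation invariant subalgebra with $\fh\cap\ker\lambda_{\sigma(a)}=\{0\}$. We claim that, after applying similarities to $T_0,\dots,T_{a-1}$ and taking limits, we have $T_{a-1}\supset\exp\fh'$ for a dilation invariant subalgebra $\fh'$ with $\dim\fh'=\dim\fh+1$.

For $j\in\N$, cover the unit sphere of $\ker\lambda_{\sigma(a)}$ by finitely many compact sets of diameter at most $1/j$. For each of these sets, consider the points $p\in H$ such that $p\exp(\R v)\subset T_{a-1}$ for some $v$ in the set. We get finitely many closed sets covering $H$, so one of them contains $H\cap B(p_j,\rho_j)$ for some $p_j\in H$ and $\rho_j>0$. The similarity $p\mapsto\delta_{j/\rho_j}(p_j^{-1}p)$ preserves $H$ and the directions of lines. In a subsequential limit we therefore have
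\[H\exp(\R v)\subset T_{a-1}\]
for a single unit vector $v\in\ker\lambda_{\sigma(a)}$. Note that $v\notin\fh$.

Now translate by $\exp(-tv)$. The translate of $T_{a-1}$ contains $\exp(\fh_t)\exp(\R v)$, where $\fh_t=e^{-t\ad v}\fh$. The Pl\"ucker coordinates of $\fh_t$ are polynomials in $t$, so $\fh_t$ converges as $t\to+\infty$ to a subalgebra $\fh_\infty$ of the same dimension. Since $\delta_s\fh_t=\fh_{st}$ and $e^{-s\ad v}\fh_t=\fh_{s+t}$, the limit is invariant under dilations and under $\ad v$. The projection of $\fh_t$ to $\fg_1$ is $\fh\cap\fg_1$ for all $t$, so $v\notin\fh_\infty$. Thus $\fh'=\fh_\infty\oplus\R v$ is a dilation invariant subalgebra, and $\exp\fh'=\exp(\fh_\infty)\exp(\R v)$ lies in a limit of the translates of $T_{a-1}$. This proves the claim.

Start with $\fh=\{0\}$ and go through $a=N,\dots,1$. Apply the claim when $\fh\cap\ker\lambda_{\sigma(a)}=\{0\}$, and otherwise just discard $T_a$. At every stage, $\exp\fh$ lies in a weak tangent of the original set $T_0$. If that set is slim, we always have $\dim(\fh\cap\fg_1)\leq1$. No nonzero vector lies in $\nu$ of the kernels, so the claim is applied at least once in any $\nu$ consecutive steps. After $N$ steps we reach $\fh=\fg$, which contradicts $\nu\geq2$.
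\end{proof}

Given $E\in\mathscr E$, a permutation $\sigma$, and $R,\e>0$, define sets $T_a=T_a(\sigma,R)$ as follows. Let $T_0=E$. Let $T_a$ consist of the points $p\in T_{a-1}$ for which some unit vector $v\in\ker\lambda_{\sigma(a)}$ satisfies
\begin{equation}\label{eq:Ta}
\dist(p\exp(sv),T_{a-1})\leq\e R\qquad\text{for all }|s|\leq R.
\end{equation}

\begin{lem}\label{lem:empty}
There is $\e=\e(\mathscr E)\in(0,1)$ such that $T_N(\sigma,R)=\emptyset$ for all $E\in\mathscr E$, $\sigma$ and $R$.
\end{lem}

\begin{proof}
Otherwise there are $\e_j\to0$, $E_j$, $R_j$ and a fixed $\sigma$ for which the last set contains a point $p_j$. Translate $p_j$ to $0$ and dilate by $(\sqrt{\e_j}R_j)^{-1}$. In \eqref{eq:Ta} the error becomes $\sqrt{\e_j}$ and the range becomes $|s|\leq1/\sqrt{\e_j}$. A subsequential limit is thus a tower of height $N$ whose largest set is a weak tangent of $\mathscr E$. This contradicts Lemma \ref{lem:tower}.
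\end{proof}

\subsection{Labels}\label{sec:labels}
Fix $E$ and $k_1$ as in Proposition \ref{prop:decomp}, and $\e$ as in Lemma \ref{lem:empty}. Choose $\theta\leq\e$ so that Lemma \ref{lem:line} holds for $u_1,\dots,u_N$. Let $\Lambda\geq3N$ be a large constant depending only on $G$, to be specified in a moment. Choose $\eta>0$ and $M\in\N$ with
\begin{equation}\label{eq:constants}
\eta=\theta/1000,\qquad\Lambda2^{-M}\leq\theta/1000.
\end{equation}

We use standard random partitions, cf.\ \cite{GKL}. For $-M\leq j\leq k_1$, put $s=\Lambda2^{-j}$ and enumerate a maximal $s/4$-separated subset of $G$. Divide $[s/4,s/2]$ into equal parts of length at most $2^{-k_1}$, and choose a division point $\tau$ uniformly at random. Assign each point of $G$ to the first net point within distance $\tau$ of it. This partitions $G$ into Borel sets of diameter at most $s$. A ball $B(p,\rho)$ with $2^{-k_1}\leq\rho\leq s$ is split only if $|d(p,z)-\tau|\leq\rho$ for one of boundedly many net points $z$. This has probability $\lesssim\rho/s$.

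Let $\mathcal P_k$ be the common refinement of these partitions over $j\leq k$. Its \emph{cells} have diameter at most $\Lambda2^{-k}$. Summing over $j$ and taking $\Lambda$ large, we obtain
\begin{equation}\label{eq:padded}
\mathbb P\big[B(p,3N2^{-k})\text{ lies in one cell of }\mathcal P_k\big]\geq\tfrac34\qquad(p\in G,\ -M\leq k\leq k_1).
\end{equation}

For each outcome of the random choices, we give every cell $Q\in\mathcal P_k$ a permutation $\sigma_Q$, thought of as the list $\sigma_Q(1),\dots,\sigma_Q(N)$. We also give some cells a label in $\{1,\dots,N\}$. Cells of different generations $k$ are regarded as different.

For $k<0$, let $\sigma_Q$ be the identity. For $k\geq0$, let $\widehat Q\in\mathcal P_{k-M}$ be the cell containing $Q$, and put $R=2^{M-k}$. The \emph{depth} of $Q$ is the least $a$ such that
\[Q\cap T_a(\sigma_{\widehat Q},R)=\emptyset.\]
The depth is at most $N$ by Lemma \ref{lem:empty}, and it is $0$ exactly when $Q$ misses $E$. Suppose that the depth $a$ is positive and that
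\begin{equation}\label{eq:active}
B(q,3aR)\subset\widehat Q\qquad\text{for some }q\in Q.
\end{equation}
Then $Q$ receives the label $\sigma_{\widehat Q}(a)$, and $\sigma_Q$ is obtained from $\sigma_{\widehat Q}$ by moving this entry to the end of the list. In all other cases $Q$ has no label and $\sigma_Q=\sigma_{\widehat Q}$.

\subsection{The packing estimate}\label{sec:packing}
Fix $i$ and a $1$-Lipschitz curve $\g:[0,\ell]\to G$. Let $L_k$ be the set of $(u_i,\eta,2^{-k})$-level times, and let $Q_k(t)\in\mathcal P_k$ be the cell containing $\g(t)$. Define
\[U_k=\{t\in[0,\ell]:\dist(t,L_k)<400\cdot2^{-k}\},\qquad S_k=\{t\in U_k:Q_k(t)\text{ has label }i\}.\]
The sets $L_k$ and $U_k$ decrease as $k$ increases.

\begin{lem}\label{lem:packing}
There is $C_0=C_0(\mathscr E)$ such that, for every outcome, $\sum|S_k|\leq C_0\ell$. Here the sum is over $0\leq k\leq k_1$ with $2^{-k}\leq\ell$.
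\end{lem}

The idea is that whenever $i$ is sent to the end of the list at some point of $\g$, it moves forward in the list on a nearby arc of definite length.

\begin{proof}
If $t\in U_k$ and $Q_k(t)$ meets $E$, let $\alpha_k(t)$ be the position of $i$ in the list $\sigma_{Q_k(t)}$. Otherwise let $\alpha_k(t)=0$. By construction,
\begin{equation}\label{eq:mono}
\alpha_k(t)\leq\alpha_{k-M}(t)\qquad\text{for }t\notin S_k.
\end{equation}
Fix $k\geq0$, and write $r=2^{-k}$ and $R=2^Mr$. Let $Z_k$ be the set of times that are not $(\theta,R)$-flat. For $1\leq a\leq N$, let
\[S_{k,a}=\{t\in S_k\setminus Z_k:\alpha_{k-M}(t)=a\},\qquad H_{k,a}=\{t:\alpha_k(t)<\alpha_{k-M}(t)=a\}.\]
The sets $S_{k,a}$ partition $S_k\setminus Z_k$. We claim that
\begin{equation}\label{eq:hole}
|H_{k,a}\cap W(t,R)|\geq\e R/4\qquad\text{for all }t\in S_{k,a}.
\end{equation}

Let $Q=Q_k(t)$ and $T_b=T_b(\sigma_{\widehat Q},R)$. Since $Q$ has label $i$ and $\sigma_{\widehat Q}(a)=i$, the depth of $Q$ is $a$. Hence there is $p\in Q\cap(T_{a-1}\setminus T_a)$. Pick $t'\in L_k$ with $|t-t'|<400r$. By \eqref{eq:level1} and \eqref{eq:level2} at $t'$, together with \eqref{eq:constants},
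\begin{gather*}
|u_i\circ\g-u_i(\g(t))|\leq\eta(200R+401r)+400r\leq\theta R\quad\text{on }W(t,R),\\
d(\g(t-200R),\g(t))\geq R-402r\geq(1-\theta)R.
\end{gather*}
Also $d(p,\g(t))\leq\Lambda r\leq\theta R$. Let $v\in\ker\lambda_i$ be the vector given by Lemma \ref{lem:line}. Because $p\notin T_a$, some point $z\in p\exp([-R,R]v)$ has $\dist(z,T_{a-1})>\e R$. The curve passes within $\e R/4$ of $z$ during $W(t,R)$. So there is an interval $I\subset W(t,R)$ of length $\e R/4$ on which $\g$ stays within $\e R/2$ of $z$.

Let $s\in I$. The cell $Q_k(s)$ has diameter at most $\Lambda r\leq\e R/2$, so it misses $T_{a-1}$. With $q$ as in \eqref{eq:active}, we have $d(\g(s),q)\leq\e R/2+R+\Lambda r<3R$. Therefore $\g(s)\in\widehat Q$ and $B(\g(s),3(a-1)R)\subset\widehat Q$. It follows that $Q_k(s)$ has depth less than $a$, and that it is labeled if its depth is positive. Thus either $Q_k(s)$ misses $E$, or an entry preceding $i$ is moved to the end of the list. In both cases $\alpha_k(s)<a$. On the other hand, $|s-t'|<400R$ and $t'\in L_{k-M}$, so $s\in U_{k-M}$ and $\alpha_{k-M}(s)=a$. This proves \eqref{eq:hole}.

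Integrating \eqref{eq:hole} over $S_{k,a}$ gives $|H_{k,a}|\geq\e|S_{k,a}|/1600$. Set
\[\beta=\frac{\e}{6400},\qquad\Phi_k=\int_0^\ell\big(1-\beta^{\alpha_k(t)}\big)\,dt\in[0,\ell].\]
In passing from $k-M$ to $k$, the integrand increases by at most $1$ on $Z_k$ and by at most $\beta^a$ on $S_{k,a}$. By \eqref{eq:mono} it increases nowhere else. On $H_{k,a}$ it decreases by at least $\beta^{a-1}/2$. Hence
\[\Phi_k-\Phi_{k-M}\leq|Z_k|+\sum_{a=1}^N\Big(\beta^a|S_{k,a}|-\tfrac12\beta^{a-1}|H_{k,a}|\Big)\leq|Z_k|-\beta^N|S_k\setminus Z_k|.\]
Sum over the stated range of $k$. The left side telescopes to at least $-M\ell$, and $\sum|Z_k|\lesssim_{\theta,M}\ell$ by Lemma \ref{lem:flat}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decomp}]
Let $F_k^i$ be the set of $p\in E$ such that, with probability at least $1/(2N)$, the ball $B(p,3\cdot2^{-k})$ lies in a cell of $\mathcal P_k$ with label $i$.

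Given $p\in E$, the event in \eqref{eq:padded} occurs for both $k$ and $k-M$ with probability at least $1/2$. In that case the cell of $p$ in $\mathcal P_k$ contains $B(p,3\cdot2^{-k})$, has positive depth, and satisfies \eqref{eq:active} with $q=p$. So it is labeled, and consequently $E=\bigcup_iF^i_k$.

If $t\in L_k$ and $\dist(\g(t),F_k^i)<3\cdot2^{-k}$, then $\mathbb P[t\in S_k]\geq1/(2N)$. Taking expectations in Lemma \ref{lem:packing} shows that $(F_k^i)_k$ is $(u_i,\eta,2NC_0)$-Carleson.
\end{proof}

\section{Embeddings into $L^1$}\label{sec:embed}

We now show that a single Lipschitz map can handle all the locations and scales of a Carleson sequence.

\begin{prop}\label{prop:embed}
For $\eta,C>0$ there are $\kappa=\kappa(\eta)>0$ and $D=D(G,\eta,C)$ with the following property. If $u$ is a coordinate and $(F_k)$ is $(u,\eta,C)$-Carleson, then there is a $1$-Lipschitz map $f:G\to L^1$ such that
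\[\|f(p)-f(q)\|_*\geq d(p,q)/D\qquad\text{whenever }p\in F_k\text{ and }\kappa2^{-k}<d(p,q)\leq2\kappa2^{-k}.\]
\end{prop}

In \S\ref{sec:sparse} we pass to sparse families of balls. In \S\ref{sec:trips} we construct auxiliary pseudometrics, and in \S\ref{sec:thicken} we use them to build $f$. The main theorems are deduced in \S\ref{sec:proofs}.

\subsection{Sparse families of balls}\label{sec:sparse}
Fix integers $n\geq2/\eta$ and $m>400C$, and put $K=100n$ and $\kappa=3/K$. For a ball $B=B(x_B,R_B)$ write
\[a_B=R_B/K,\qquad b_B=a_B/n.\]
For each $k$, take the balls of radius $2^{-k}$ centered at the points of a maximal $2^{-k}/(16nK)$-separated subset of $F_k$. Each point of $F_k$ is within $b_B/16$ of the center of one of these balls $B$. By the doubling property, the collection of all these balls splits into $\lesssim_n1$ families $\mathcal F$, in each of which
\begin{enumerate}
\item distinct balls of the same radius $R$ have centers more than $10R$ apart;
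\item distinct radii have ratio at least $K$.
\end{enumerate}

Within such a family, call $B$ an \emph{ancestor} of $B'$ if $R_B>R_{B'}$ and $d(x_B,x_{B'})<2R_B$. A ball has at most one ancestor of each radius. Working from large balls to small ones, color $\mathcal F$ with $m+1$ colors so that no ball shares its color with any of its $m$ smallest ancestors. Let $\mathcal B$ be one color class. Then
\begin{equation}\label{eq:sparse}
\begin{gathered}
\text{if $B,B'\in\mathcal B$ and $B$ is an ancestor of $B'$,}\\
\text{then $B'$ has $m$ ancestors in $\mathcal F$ of radius at most $a_B$.}
\end{gathered}
\end{equation}
We keep $\mathcal B$ fixed until the end of \S\ref{sec:thicken}.

\subsection{Shortcuts along level sets}\label{sec:trips}
We allow free travel within the level sets of $u$ near the centers of the balls, and show that this does not collapse larger scales. The construction is related to the width functions of \cite{ACP} and to the shortcut metrics of \cite{LLR}.

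A \emph{walk} is a $1$-Lipschitz curve along which $u$ is $(1/n)$-Lipschitz. A \emph{jump in $B\in\mathcal B$} is an instantaneous move between two points of $\overline B(x_B,21a_B)$ with the same value of $u$. A \emph{trip} is a finite concatenation of walks and jumps, each jump being in a specified ball of $\mathcal B$. Its \emph{duration} is the total time of its walks. The reverse of a trip is a trip.

\begin{lem}\label{lem:trip}
Let $B\in\mathcal B$. If a trip starts in $B$, has duration at most $a_B$, and jumps only in balls smaller than $B$, then its endpoints are less than $2a_B$ apart.
\end{lem}

\begin{proof}
We use induction on the radius. Assume the lemma for all balls of $\mathcal B$ smaller than $B$, write $a=a_B$, and suppose that some trip violates the conclusion. Stop it as soon as its distance from the starting point is at least $2a$. Then $B$ is an ancestor of every ball in which it jumps. After inserting short pauses, we may describe the trip by a right continuous map $\zeta:[0,T]\to G$, with $T\leq1.1a$, whose jumps occur at distinct times in $(0,T)$.

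\emph{Step 1: grouping the jumps.} Go through the jumps in order of nonincreasing radius. To a jump at time $t'$ in a ball $B'$ associate the interval $(t'-na_{B'},t'+na_{B'}]$. Select the jump if $t'$ lies in none of the intervals of the previously selected jumps. Denote the times and balls of the selected jumps by $t_j$ and $B_j=B(x_j,R_j)$, and write $a_j=a_{B_j}$.

Let $J_j$ be the part of the $j$th selected interval that lies in $(0,T]$ and in no earlier selected interval. The earlier intervals are at least as long and miss $t_j$, so $J_j$ is a half-open interval containing $t_j$. The $J_j$ are disjoint and contain all jump times. Every jump during $J_j$ is in a ball of radius at most $R_j$.

Since $|t_j-t_{j'}|\geq n\max\{a_j,a_{j'}\}$ for $j\neq j'$, the open intervals of length $na_j$ centered at the $t_j$ are disjoint. Also $na_j=R_j/100\leq a/100$. Therefore
\begin{equation}\label{eq:sumR}
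\sum_jR_j\leq100(T+a/100)\leq111a.
\end{equation}

\emph{Step 2: replacing the trip by a curve.} Cut $J_j$ at $t_j$, and cut each side into $n$ equal, possibly empty, half-open pieces. The piece $(s,s']$ is a trip from $\zeta(s)$ to $\zeta(s')$ of duration at most $a_j$. We claim that if one of these two points lies in $B_j$, then they are at most $46a_j$ apart.

To see this, traverse the piece from that point and split it at its jumps in balls of radius $R_j$. By the induction hypothesis, the first part moves less than $2a_j$. The next jump, if there is one, is then in $B_j$, because the other balls of that radius are too far away. So the second part also starts in $B_j$, and the argument repeats. The first and last parts each move less than $2a_j$, and any jumps in $B_j$ have their endpoints in $\overline B(x_j,21a_j)$. This gives the claim.

Now $\zeta(t_j)\in\overline B(x_j,21a_j)$ and $21a_j+46na_j<R_j$. Moving outward from $t_j$, we see that the claim applies to all $2n$ pieces. Replace each piece by a geodesic traversed at constant speed in time $50a_j$. Doing this for all $j$, and keeping the rest of $\zeta$, we get a $1$-Lipschitz curve $\g:[0,\ell]\to G$ with the same endpoints as $\zeta$.

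The interval $J_j$ has become a closed interval $J_j'$ of length $R_j$, whose midpoint is mapped to $\zeta(t_j)$. The complement of $\bigcup_jJ_j'$ has measure at most $1.1a$, and $2a\leq\ell\leq113a$ by \eqref{eq:sumR}. Let $w$ be obtained from $u\circ\g$ by affine interpolation across each inserted geodesic. Then
\begin{equation}\label{eq:w}
w\text{ is $(1/n)$-Lipschitz},\qquad w=u\circ\g\text{ off }\textstyle\bigcup_jJ'_j,\qquad|w-u\circ\g|\leq50a_j=R_j/(2n)\text{ on }J_j'.
\end{equation}

\emph{Step 3: applying the Carleson condition.} Let $\phi(t)=d(\g(0),\g(t))-t/200$, and let $A$ be the set of $t$ with $\phi(t)=\max_{s\leq t}\phi(s)$. Each $t\in A$ satisfies \eqref{eq:level1}. The running maximum of $\phi$ is $1$-Lipschitz and is locally constant off $A$. So $|A|\geq\phi(\ell)\geq2a-113a/200$, and the set $A'=A\cap\bigcup_jJ_j'$ satisfies
\[|A'|\geq|A|-1.1a\geq\ell/400.\]

Fix $t\in A'$, and choose an index $*$ maximizing $R_j-\dist(t,J_j')$. The maximum is positive, so $\dist(t,J'_*)<R_*$ and
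\begin{equation}\label{eq:near}
d(\g(t),x_*)\leq R_*+R_*/2+21a_*<2R_*.
\end{equation}
Maximality also gives $R_j\leq R_*+|s-t|$ whenever $s\in J'_j$. Hence, by \eqref{eq:w}, for all $s\in[0,\ell]$,
\[|u(\g(s))-u(\g(t))|\leq\frac{|s-t|}n+\frac{2R_*+|s-t|}{2n}\leq\eta(|s-t|+R_*).\]
Thus $t$ is $(u,\eta,R_*)$-level.

By \eqref{eq:sparse}, the ball $B_*$ has $m$ ancestors with distinct radii $2^{-k}\in[KR_*,a]$. For each of these $k$ we have $2^{-k}\leq\ell$, the time $t$ is $(u,\eta,2^{-k})$-level, and $\dist(\g(t),F_k)<3\cdot2^{-k}$ by \eqref{eq:near}. The Carleson condition yields $m|A'|\leq C\ell$. This contradicts $m>400C$.
\end{proof}

For $B\in\mathcal B$, let $\rho_B(p,q)$ be $1/n$ times the infimal duration of a trip from $p$ to $q$ that jumps only in balls smaller than $B$. This is a pseudometric. Define the \emph{core} of $B$ to be $\Omega_B=\overline B(x_B,7a_B)$.

\begin{lem}\label{lem:rho}
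For $B\in\mathcal B$ and $p,q\in G$, the following hold.
\begin{enumerate}
\item $|u(p)-u(q)|\leq\rho_B(p,q)\leq d(p,q)$.
\item $\rho_B(p,q)=|u(p)-u(q)|$ if $p,q\in\Omega_{B'}$ for a smaller ball $B'\in\mathcal B$.
\item $\rho_B(x_B,q)\geq b_B$ if $d(x_B,q)\geq2a_B$.
\end{enumerate}
\end{lem}

\begin{proof}
Along a trip, $u$ is a $(1/n)$-Lipschitz function of time, and a geodesic of speed $1/n$ is a walk. This gives (1). For (2), write $u=\lambda\circ\pi$ and choose a unit vector $v$ with $\lambda(v)=1$. Walk at speed $1/n$ from $p$ to $p\exp((u(q)-u(p))v)$. This point lies in $\overline B(x_{B'},21a_{B'})$, so we can jump from it to $q$. Part (3) follows from Lemma \ref{lem:trip}.
\end{proof}

\subsection{Thickening a geodesic}\label{sec:thicken}
Call $f:G\to L^1$ \emph{admissible} if it is $1$-Lipschitz and $\int_0^1f(p)=u(p)$ for all $p$. Call it \emph{straight} on a set $\Omega$ if $\|f(p)-f(q)\|_1=|u(p)-u(q)|$ for all $p,q\in\Omega$.

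\begin{lem}\label{lem:thicken}
Let $B\in\mathcal B$, and write $x,a,b,\Omega$ for $x_B,a_B,b_B,\Omega_B$. If $f$ is admissible and straight on $\Omega$, then there is an admissible $\tilde f$ such that
\begin{enumerate}
\item $\tilde f=f$ outside $B(x,2a)$, and $\|\tilde f(p)-f(p)\|_1\leq b/2$ for all $p$;
\item $\tilde f$ is straight on $\Omega_{B'}$ whenever $B'\in\mathcal B$ is smaller than $B$ and $\Omega_{B'}\subset\Omega$;
\item $\|\tilde f(x)-\tilde f(q)\|_*\geq b/4$ for all $q\in\Omega\setminus B(x,2a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Subtracting constants from $u$ and $f$, we may assume that $u(x)=0$ and $f(x)=0$. On $\Omega$ we have $f=g\circ u$, where $g:[-7a,7a]\to L^1$ is isometric and $\int g(t)=t$. In particular, $g(t)\geq g(s)$ almost everywhere when $t\geq s$.

Cut $[0,1]$ into two intervals $I_1,I_2$, on each of which $g(b)-g(-b)$ has integral $b$. The functions $\mu_j(t)=\int_{I_j}g(t)$ are nondecreasing and add up to $t$. So $h=\mu_1-\mu_2$ is $1$-Lipschitz, with $h(0)=0$ and $h(b)=h(-b)$. Exchanging $I_1$ and $I_2$ if necessary, assume that $h(\pm b)\geq0$. Comparing $h(t)$ with its value at the nearest of the points $0,\pm b$, we get
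\begin{equation}\label{eq:h}
h(t)\geq b/2-\max\{|t|,b\}.
\end{equation}

Since $\|(g(t)-g(s))1_{I_j}\|_1=|\mu_j(t)-\mu_j(s)|$, we can write $g(t)1_{I_j}=g_j(\mu_j(t))$, where $g_j$ is an isometric map from a compact interval into $L^1(I_j)$ with $\int g_j(s)=s$. Extend $g_j$ to $\R$ with the same two properties, by continuing it in the direction $1_{I_j}/|I_j|$.

On $\Omega$, define
\[H=\max\big\{h\circ u,\ b/2-\rho_B(x,\cdot)\big\},\qquad\tilde f=g_1\Big(\frac{u+H}2\Big)+g_2\Big(\frac{u-H}2\Big).\]
Then $\int\tilde f=u$ and $\|\tilde f-f\|_1=H-h\circ u$. This difference is at most $b/2$, because $h\circ u\geq-|u|\geq-\rho_B(x,\cdot)$. Outside $B(x,2a)$ we have $\rho_B(x,\cdot)\geq\max\{|u|,b\}$ by Lemma \ref{lem:rho}, so there the difference vanishes by \eqref{eq:h}. Setting $\tilde f=f$ off $\Omega$, we obtain (1).

For $p,q\in\Omega$, let $\Delta$ denote the increment of a function from $q$ to $p$. Since $g_1$ and $g_2$ take values in functions supported on disjoint intervals,
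\begin{equation}\label{eq:norms}
\|\Delta\tilde f\|_1=\max\{|\Delta u|,|\Delta H|\},\qquad\|\Delta\tilde f\|_*\geq\tfrac12(|\Delta u|+|\Delta H|).
\end{equation}
By Lemma \ref{lem:rho}(1), $H$ is $1$-Lipschitz. So $\tilde f$ is $1$-Lipschitz on $\Omega$, and it is also $1$-Lipschitz outside $B(x,2a)$. As $G$ is geodesic, $\tilde f$ is admissible.

On the core of a smaller ball, Lemma \ref{lem:rho}(2) gives $|\Delta H|\leq|\Delta u|$, and (2) follows from \eqref{eq:norms}. Finally, $H(x)=b/2$, while $H(q)=h(u(q))\leq|u(q)|$ for $q$ as in (3). So (3) also follows from \eqref{eq:norms}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
The map $p\mapsto u(p)1_{[0,1]}$ is admissible and straight on $G$. Starting from it, apply Lemma \ref{lem:thicken} to the finitely many balls of $\mathcal B$ in order of nonincreasing radius. When $B$ is treated, the core of each later ball either lies in $\Omega_B$ or misses $B(x_B,2a_B)$, and the first case occurs only for smaller balls. The map therefore remains straight on all later cores, and the process can continue. Let $f_{\mathcal B}$ be the final map.

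Let $B\in\mathcal B$, and use the notation of Lemma \ref{lem:thicken}. Later steps for balls of the same radius do not change the map on $\Omega$. At each smaller radius, at most one step changes the value at a given point. Hence the later steps move each value on $\Omega$ by a total of at most $\frac b2\sum_{j\geq1}K^{-j}\leq b/32$.

Suppose that $d(p,x)\leq b/16$ and $3a<d(p,q)\leq6a$. Then $q\in\Omega\setminus B(x,2a)$, and so
\[\|f_{\mathcal B}(p)-f_{\mathcal B}(q)\|_*\geq\frac b4-\frac{2b}{32}-\frac b{16}=\frac b8\geq\frac{d(p,q)}{48n}.\]
Since $3a=\kappa R_B$, every pair in the statement is of this form for some class $\mathcal B$. The number of classes is bounded in terms of $G$, $n$ and $m$. Combining the maps $f_{\mathcal B}$ by \eqref{eq:concat} finishes the proof.
\end{proof}

\subsection{Proofs of the embedding theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:carnot}]
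We prove the theorem with one constant for all members of a slim family $\mathscr E$, which we may assume to be closed under dilations. Take $\eta,C$ from Proposition \ref{prop:decomp} and then $\kappa,D$ from Proposition \ref{prop:embed}.

Let $E$ be a finite subset of a member of $\mathscr E$. After a dilation, $\diam E\leq2\kappa$. Choose $k_1$ so that all nonzero distances in $E$ exceed $\kappa2^{-k_1}$. Apply Proposition \ref{prop:embed} to each of the $N$ sequences $(F^i_k)_k$ of Proposition \ref{prop:decomp}, and combine the resulting maps by \eqref{eq:concat}. We get a $1$-Lipschitz map $f$ with
\[\|f(p)-f(q)\|_*\geq d(p,q)/(ND)\qquad\text{for all }p,q\in E.\]
By Lemma \ref{lem:james}, $c_V(E)\leq4ND$ for every non-superreflexive $V$. This includes $V=L^1$, and $c_{L^1}=\cfin_{L^1}$ on subsets of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:porous}, the $c$-porous subsets of $\bH$ form a slim family. The preceding proof gives (1)$\Rightarrow$(3), with a bound depending only on $c$. Taking $V=L^1$ gives (3)$\Rightarrow$(2). If $E$ is not porous, then $\bH$ is a weak tangent of $E$, so $c_{L^1}(E)\geq c_{L^1}(\bH)$. The latter is infinite by \cite{CK10}. This gives (2)$\Rightarrow$(1).
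\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:carnot}]
A rank two subgroup is a Carnot group, and by homogeneity the restriction of $d$ is comparable to its own Carnot--Carath\'eodory metric. No nonabelian Carnot group embeds into $L^1$ \cite[Theorem 1.2]{EGLNN}. Under the hypothesis of (1), all rank two subgroups are nonabelian, so a set that embeds into $L^1$ must be slim. The converse is Theorem \ref{thm:carnot}.

If $G$ has rank two, then (1) applies, and the slim sets are the porous sets by Lemma \ref{lem:porous}. If the rank is at least three, take the subgroup generated by two noncommuting horizontal vectors. It does not embed into $L^1$, but it lies in a level set of a coordinate and is therefore porous.
\end{proof}

\section{Nonembeddability into other Banach spaces}\label{sec:rnp}

In this section $G=\bH$. The function $y$ is a coordinate, so $\R\times A\times\R$ is porous in $\bH$ whenever $A$ is porous in $\R$. In particular, the sets $X$ and $Y$ of the introduction are porous.

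The proof of Theorem \ref{thm:rnp} differentiates along a single family of lines. The underlying principle, that an embedding forces such lines to be infinitesimally parallel, also appears in the splitting theorems of \cite{DE,CES}.

\begin{proof}[Proof of Theorem \ref{thm:rnp}]
Let $\mu$ be the measure on $X'=\R\times\mathcal C\times\R$ given by Lebesgue measure in $x$ and $z$ and the Cantor measure in $y$. Put $s=\log2/\log3$. The slices $\{y=\text{const}\}$ of a ball of radius $r$ have area $\lesssim r^3$. They have area $\simeq r^3$ when $y$ is within $r/2$ of its value at the center. Hence $\mu(B(p,r))\simeq r^{3+s}$ for $p\in X'$ and $r\leq1$, and the Lebesgue differentiation theorem holds for $\mu$.

Let $V$ have the Radon--Nikod\'ym property, and let $f:X\to V$ be $1$-Lipschitz. The right translations $p\mapsto p\cdot(t,0,0)$ preserve $\mu$. Lipschitz curves in $V$ are differentiable almost everywhere, so by Fubini's theorem
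\[g(p)=\frac d{dt}\Big|_{t=0}f(p\cdot(t,0,0))\]
exists for $\mu$-almost every $p\in X$. The function $g$ is bounded and strongly measurable. Fix a Lebesgue point $p_0=(x_0,y_0,z_0)$ of $g$ with $x_0,z_0\in(0,1)$.

Fix $A\geq1$ and let $r=3^{-j}$ tend to $0$. Let $I$ be the left third of the interval of length $3r$ that contains $y_0$ in the construction of $\mathcal C$. Put
\[P=X'\cap B(p_0,6r)\cap\{y\in I\},\qquad\xi=(Ar,0,0),\qquad\omega=(0,2r,0).\]
Then $\mu(P)\simeq r^{3+s}$. Right translation by $\omega$ maps $X'\cap\{y\in I\}$ into $X'$ and preserves $\mu$ there. For $p\in P$ and small $r$, the points
\[p,\qquad p_1=p\xi,\qquad p_2=p_1\omega,\qquad p_3=p_2\xi^{-1},\qquad p_4=p_3\omega^{-1}=p\cdot(0,0,2Ar^2)\]
lie in $X\cap B(p_0,12Ar)$. So do the horizontal segments from $p$ to $p_1$ and from $p_2$ to $p_3$.

Integrate $g$ along these two segments and average over $P$. The contributions of the constant $g(p_0)$ cancel, and we get
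\[\frac1{\mu(P)}\int_P\|f(p_1)-f(p)+f(p_3)-f(p_2)\|\,d\mu(p)\leq\frac{2Ar}{\mu(P)}\int_{B(p_0,12Ar)}\|g-g(p_0)\|\,d\mu=o(r).\]
Also $d(p_1,p_2)=d(p_3,p_4)=2r$. For small $r$, some $p\in P$ therefore has $\|f(p_4)-f(p)\|\leq5r$, whereas $d(p_4,p)\simeq\sqrt A\,r$. Since $A$ is arbitrary, $f$ is not bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:test}]
Theorem \ref{thm:main} gives (1)$\Rightarrow$(2). Ostrovskii \cite{Ost12} proved that a metric space whose balls are finite embeds into $V$ as soon as its finite subsets do so with bounded distortion. Applied to the porous set $Y$, this gives (2)$\Rightarrow$(3).

Assume (3). The sets $\delta_{3^{-j}}Y$ converge to a set containing $X$. Hence $\cfin_V(X)<\infty$, and $X$ embeds into an ultrapower of $V$. If $V$ were superreflexive, this ultrapower would be reflexive and would have the Radon--Nikod\'ym property. Theorem \ref{thm:rnp} rules this out.
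\end{proof}

\end{document}
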